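\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\oM}{\overline{\mathcal{M}}}
\newcommand{\Mgn}{\overline{\mathcal{M}}_{g,n}}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\Amp}{\operatorname{Amp}}
\newcommand{\ct}{\mathrm{ct}}
\newcommand{\rt}{\mathrm{rt}}
\newcommand{\sfB}{\mathsf{B}}
\newcommand{\sfK}{\mathsf{K}}

\title{Hodge--Riemann relations for $\lambda_g$ and $\DR_g(a)\lambda_g$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the cohomology of $\Mgn$, modulo the annihilator of $\lambda_g$ or of its product with any number of double ramification cycles, satisfies the hard Lefschetz theorem and the Hodge--Riemann relations. We deduce a weak Lefschetz theorem for $\DR_g(a)\lambda_g$. The same method shows that the boundary correction behind Pixton's counterexample to Faber's conjecture in genus $25$ exists and is unique in cohomology in every genus. This gives a canonical pairing on the pure part of $H^{g-1}(\cM_g)$.
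\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In~\cite{BHS} Buryak, Hern\'andez Iglesias, and Shadrin proposed a formula for $\DR_g(1,-1)\lambda_g$ as a sum over bamboos. It was proved in~\cite{BS}, and the equivalence of the double ramification and Dubrovin--Zhang hierarchies that motivated it is now a theorem~\cite{BLS,BSS}. The double ramification hierarchy pairs $\DR_g(a)\lambda_g$ with the classes of a cohomological field theory, which need not be tautological. It is therefore natural to ask about the whole ideal generated by $\DR_g(a)\lambda_g$ in cohomology.

For $\lambda_g\lambda_{g-1}$ and $\lambda_g$ the corresponding question about tautological classes is classical. Faber conjectured that $R^*(\cM_g)$, with the pairing given by $\lambda_g\lambda_{g-1}$, behaves like the algebraic cohomology of a smooth projective variety of dimension $g-2$~\cite{Faber}. A parallel picture was proposed for $\lambda_g$ and curves of compact type~\cite{FP}. In both cases Poincar\'e duality already fails: see~\cite{Petersen,CLS} for compact type and~\cite{Pixton} for $\cM_{25}$.

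In this paper we show that all of the expected structure is present once the tautological ring is replaced by the full cohomology modulo the annihilator of the class that defines the pairing. This holds for all $g$ and $n$, and it persists after multiplication by double ramification cycles. For $\DR_g(1,-1)\lambda_g$ the Lefschetz operator can be taken to be an explicit sum of bamboo divisors. As an application we answer cohomological versions of two questions from~\cite{Pixton}.

The main tool is the descent lemma of Cattani--Kaplan--Schmid~\cite{CKS} and Kashiwara--Kawai~\cite{KK}. Studying Chern classes through Lefschetz theory on a projective bundle goes back to Bloch and Gieseker~\cite{BG}, and Ross and Toma~\cite{RT} obtained in this way Hodge--Riemann relations in bidegree $(1,1)$ for Schur classes of ample bundles. Here Mumford's relation makes the argument work in all degrees.

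Our results fall short of the main open problem in this area, the completeness of the Faber--Zagier relations. We also do not prove that the algebras considered here are generated by tautological classes, or that our boundary corrections are tautological.

\subsection*{Organization of the paper}
Section~\ref{sec:results} contains the main theorem, its consequences for double ramification cycles, and the comparison with the conjectures of Faber and the questions of Pixton. All proofs are in Section~\ref{sec:proofs}.

\section{The main theorem and its consequences}\label{sec:results}

\subsection{Notation}
We work over $\mathbb C$ and assume $g\ge1$. Cohomology has real coefficients and carries its usual rational and Hodge structures. The degree of a class is its cohomological degree. We write $\kappa_1=12\lambda_1-\delta+\sum\psi_i$, where $\delta$ is the class of the boundary; this class is ample~\cite{Cornalba}.

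Let $X$ be a connected smooth proper Deligne--Mumford stack with projective coarse space, and let $\gamma$ be a real class of type $(c,c)$ on $X$. Put
\[
\sfK(\gamma):=H^*(X)/\Ann(\gamma),\qquad D:=\dim X-c .
\]
The ideal $\Ann(\gamma)$ is the radical of the form $\int_X\gamma\alpha\beta$. Hence $\sfK(\gamma)$ satisfies Poincar\'e duality with top degree $2D$, and each $\sfK^k(\gamma)$ is a Hodge structure of weight $k$. We call $D$ the \emph{dimension} of $\gamma$. A real $(1,1)$-class $\ell$ \emph{polarizes} $\sfK(\gamma)$ if for all $k\le D$ the following hold.
\begin{itemize}
\item[(HL)] The map $\ell^{D-k}\colon\sfK^k(\gamma)\to\sfK^{2D-k}(\gamma)$ is an isomorphism.
\item[(HR)] If $0\ne\alpha\in\sfK^{p,q}(\gamma)$, $p+q=k$, and $\ell^{D-k+1}\alpha=0$, then
\[
i^{p-q}(-1)^{k(k-1)/2}\int_X\gamma\,\ell^{D-k}\alpha\,\overline{\alpha}>0 .
\]
\end{itemize}
For $\gamma=0$ these conditions are empty.

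Throughout, $(\Lambda,U)$ is one of the two pairs
\[
(\lambda_g,\ \cM_{g,n}^{\ct}),\qquad(\lambda_g\lambda_{g-1},\ \cM_{g,n}^{\rt}).
\]
In both cases $\Lambda$ pulls back to zero under the gluing map of every boundary divisor in $\Mgn\setminus U$. Let $\Amp(U)\subset H^2(\Mgn)$ be the set of positive linear combinations of $\mathbb Q$-divisor classes whose restrictions to $U$ are ample on its coarse space. We say that a class \emph{vanishes on the boundary} if its pull-backs under the gluing maps of all boundary divisors are zero.

\subsection{Hodge--Riemann relations}

\begin{theorem}\label{thm:main}
Let $r\ge0$, let $a^1,\dots,a^r\in\mathbb Z^n$ be vectors whose entries sum to zero, and let
\[
\gamma=\Lambda\cdot\DR_g(a^1)\cdots\DR_g(a^r)\cdot\psi_1^{d_1}\cdots\psi_n^{d_n}.
\]
Then every class in $\Amp(U)$ polarizes $\sfK(\gamma)$.
\end{theorem}

Thus $\lambda_g$ and $\DR_g(a)\lambda_g$ behave like smooth projective varieties of dimensions $2g-3+n$ and $g-3+n$. It matters that $\Amp(U)$ is larger than the ample cone of $\Mgn$. The applications below use polarizations that contain no multiple of $\lambda_1$.

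\subsection{Lefschetz theorems for the double ramification cycle}

\begin{theorem}\label{thm:weak}
Let $\gamma=\DR_g(a)\lambda_g$, where all $a_i\neq0$, and let $\alpha\in H^k(\Mgn)$. The algebra $\sfK(\gamma)$ is polarized by a linear combination of separating boundary divisors. Moreover:
\begin{enumerate}
\item if $k<g-3+n$ and $\gamma\alpha$ vanishes on the boundary, then $\gamma\alpha=0$;
\item if $k>g-3+n$, then $\gamma\alpha=\sum_\Delta\gamma\,[\Delta]\,\alpha_\Delta$ for some classes $\alpha_\Delta$, where $\Delta$ runs over the separating boundary divisors.
\end{enumerate}
\end{theorem}

For two points this can be made explicit. Let $\sfB^g:=\DR_g(1,-1)\lambda_g$; by~\cite{BS} this is the bamboo class of~\cite{BHS}. As in~\cite{BHS}, we write $\diamond$ for the push-forward that joins the second point of one curve to the first point of another. Put
\[
\Delta_h:=1|_{\oM_{h,2}}\diamond1|_{\oM_{g-h,2}},\qquad L_g:=\sum_{h=1}^{g-1}h(g-h)\,\Delta_h .
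\]

\begin{theorem}\label{thm:bamboo}
The class $L_g$ polarizes $\sfK(\sfB^g)$. For $j\ge 0$ the class $L_g^j\,\sfB^g$ is a linear combination of bamboos $\sfB^{g_0}\diamond\cdots\diamond\sfB^{g_j}$. For every $\alpha\in H^{g-1+j}(\oM_{g,2})$ the class $\alpha\,\sfB^g$ is a multiple of this combination by a class of degree $g-1-j$.
\end{theorem}

In degrees $0$ and $2$, Theorem~\ref{thm:main} gives inequalities of Khovanskii--Teissier type. Let $e_1,\dots,e_n$ be the standard basis of $\mathbb Z^n$.

\begin{corollary}\label{cor:concave}
The integrals $I(d):=\int_{\Mgn}\DR_g(a)\lambda_g\prod\psi_i^{d_i}$ are nonnegative, and
\[
I(d)^2\ge I(d+e_i-e_j)\,I(d-e_i+e_j)\qquad\text{if $i\ne j$ and $d_i,d_j\ge1$}.
\]
\end{corollary}

\subsection{Relation to the conjectures of Faber}
The \emph{$\gamma$-pairing} is the form $\int\gamma\alpha\beta$ restricted to tautological classes. Its kernel contains the tautological classes in $\Ann(\gamma)$, but a priori it may be larger.

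\begin{corollary}\label{cor:Faber}
\begin{enumerate}
\item If the $\Lambda$-pairing on $R^*(U)$ is perfect, then $R^*(U)$ satisfies hard Lefschetz and Hodge positivity with respect to $\kappa_1$.
\item Let $\gamma$ be as in Theorem~\ref{thm:main}, of dimension $D$, and let $2d\le D$. Suppose that all rational Hodge classes in $\sfK^{2d-2}(\gamma)$ are tautological. Then every $\alpha\in R^d(\Mgn)$ in the kernel of the $\gamma$-pairing satisfies $\gamma\alpha=0$ in cohomology.
\end{enumerate}
\end{corollary}

So the Lefschetz and positivity properties predicted in~\cite{Faber} follow from Poincar\'e duality in every case where the latter holds.

\subsection{Relation to the construction of Pixton}
Let $g\ge2$. For $1\le h\le g/2$ let $\iota_h\colon\oM_{h,1}\times\oM_{g-h,1}\to\oM_g$ be the gluing map. Pixton~\cite{Pixton} detects a class in the kernel of Faber's pairing on $R^{12}(\cM_{25})$ by integrating it against a class of the form
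\begin{equation}\label{eq:detector}
\lambda_g\lambda_{g-2}\,\widetilde A,\qquad\widetilde A=A+\sum_h\iota_{h*}\beta_h,
\end{equation}
that vanishes on the boundary. There $A$ is a polynomial in the kappa classes, and $A$ and the $\beta_h$ are found by computer. In~\cite[Question~4.2(a),(b)]{Pixton} he asks whether such $\beta_h$ exist, and are unique, for $A=\kappa_m$ and all $g=2m+1$. Existence amounts to the divisibility of $\kappa_m$ by $\psi^i$ on $\cM_{2m+1-i,1}$.

We prove the cohomological versions of these statements, for arbitrary classes in place of $\kappa_m$.

\begin{proposition}\label{prop:psi}
For $h\ge1$ the class $\psi$ polarizes the algebra $\sfK(\lambda_h\lambda_{h-1})$ of $\oM_{h,1}$. In particular, for $h=2m+1-i$ and $0\le i\le m$, every element of degree $2m$ of this algebra is uniquely divisible by $\psi^i$.
\end{proposition}

Let $W^{k}(\cM_g)$ be the pure part of $H^k(\cM_g)$, that is, the image of $H^k(\oM_g)$.

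\begin{theorem}\label{thm:pairing}
Let $g\ge2$ and $A\in H^k(\oM_g)$, where $k\ge g-1$.
\begin{enumerate}
\item There are classes $\beta_h$ of degree $k-2$ for which~\eqref{eq:detector} vanishes on the boundary.
\item For $k=g-1$ the resulting class $A^\sharp:=\lambda_g\lambda_{g-2}\widetilde A$ is unique and depends only on $A|_{\cM_g}$. The formula
\[
Q(A,A'):=\int_{\oM_g}A^\sharp A'
\]
defines a rational $(-1)^{g-1}$-symmetric bilinear form on $W^{g-1}(\cM_g)$.
\item Let $A$ be a complex class of type $(p,q)$, with $p+q=k=g-1$. If $\lambda_g\lambda_{g-1}A=0$, $\kappa_1A^\sharp=0$, and $A^\sharp\ne0$, then
\[
i^{p-q}(-1)^{k(k-1)/2}\,Q(A,\overline A)>0 .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
In particular, $R^m(\cM_{2m+1})$ carries a canonical symmetric bilinear form, although its products lie in $R^{2m}(\cM_{2m+1})=0$. By uniqueness, the detector of~\cite{Pixton} equals $A^\sharp$ for the kappa polynomial $A$ found there. Hence for $g=25$ the form $Q$ detects the kernel of Faber's pairing.
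\end{remark}

\section{Proofs}\label{sec:proofs}

\subsection{The descent lemma}
For $X$ as in Section~\ref{sec:results}, every ample real class polarizes $\sfK(1)=H^*(X)$. The following is a special case of the descent lemma for polarized Hodge--Lefschetz modules~\cite{CKS,KK}; see~\cite[Section~3]{Cattani} for this formulation.

\begin{proposition}\label{prop:descent}
Let $\ell$ and $\nu$ be real $(1,1)$-classes. If $\ell+t\nu$ polarizes $\sfK(\gamma)$ for all $t\ge0$, then $\ell$ polarizes $\sfK(\gamma\nu)\cong\nu\,\sfK(\gamma)$.
\end{proposition}

Induction on the number of factors gives the form in which we use it.

\begin{corollary}\label{cor:descent}
Let $\mathcal C$ be a set of classes that polarize $\sfK(\gamma)$. Suppose that $\mathcal C+t\nu_i\subset\mathcal C$ for all $t\ge0$ and $i=1,\dots,s$. Then every class in $\mathcal C$ polarizes $\sfK(\gamma\nu_1\cdots\nu_s)$.
\end{corollary}

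We also use a theorem of Deligne~\cite[Corollaire~8.2.8]{Deligne}: for $V\subset X$ open, the kernel of $H^*(X)\to H^*(V)$ is spanned by push-forwards from resolutions of the components of $X\setminus V$.

\subsection{The Hodge classes}
Let $Y$ be obtained from $\Mgn$ by a sequence of blow-ups with smooth centers, possibly empty. We keep the same notation for classes pulled back to $Y$. Let $p\colon P\to Y$ be the bundle of one-dimensional quotients of the Hodge bundle $\mathbb E$, and let $\xi=c_1(\mathcal O_P(1))$. The class $\xi$ is relatively ample, and it is nef because $\mathbb E$ is nef~\cite{Kollar}. Mumford's relation $c(\mathbb E)c(\mathbb E^\vee)=1$~\cite{Mumford} gives $\lambda_g^2=0$ and
\begin{equation}\label{eq:Segre}
p_*\xi^{g-1+i}=\big[c(\mathbb E^\vee)^{-1}\big]_i=\lambda_i,\qquad i\ge0,
\end{equation}
where $\lambda_i=0$ for $i>g$.

\begin{lemma}\label{lem:Hodge}
Every ample real class $H$ on $Y$ polarizes $H^*(Y)/\Ann(\Lambda)$.
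\end{lemma}

\begin{proof}
Let $\Lambda=\lambda_g$. The classes $H+t\xi$, $t>0$, are ample on $P$. By Corollary~\ref{cor:descent} they polarize $\sfK(\xi^{2g-1})$. The ring $H^*(P)$ is generated by $\xi$ over $H^*(Y)$, and by~\eqref{eq:Segre}, for $\alpha\in H^*(Y)$,
\[
\int_P\xi^{2g-1}\cdot\xi^j\alpha=
\begin{cases}\int_Y\lambda_g\alpha,&j=0,\\0,&j\ge1.\end{cases}
\]
Therefore $\xi=0$ in $\sfK(\xi^{2g-1})$, and pull-back identifies $H^*(Y)/\Ann(\lambda_g)$ with $\sfK(\xi^{2g-1})$. This identification respects the Hodge structures and the integrals, and it takes $H$ to $H+\xi$.

Let $\Lambda=\lambda_g\lambda_{g-1}$. On $T:=P\times_YP$ we have two nef classes $\xi_1,\xi_2$, and $H+t_1\xi_1+t_2\xi_2$ is ample for $t_1,t_2>0$. These classes polarize $\sfK(\xi_1^{2g-1}\xi_2^{2g-2})$. We have
\[
\int_T\xi_1^{2g-1}\xi_2^{2g-2}\cdot\xi_1^{i}\xi_2^{j}\alpha=\int_Y\lambda_{g+i}\lambda_{g-1+j}\,\alpha ,
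\]
which vanishes unless $i=j=0$, since $\lambda_g^2=0$. We conclude as before.
\end{proof}

\subsection{Enlarging the cone}

\begin{lemma}\label{lem:model}
If $\mu\colon Y\to\Mgn$ is an isomorphism over $U$, then $\mu^*$ induces an isomorphism $\sfK(\Lambda)\to H^*(Y)/\Ann(\Lambda)$. The image of a class of $Y$ in this algebra depends only on its restriction to $U$.
\end{lemma}

\begin{proof}
Let $Z$ be a resolution of a component of $Y\setminus U$. It maps into a boundary divisor contained in $\Mgn\setminus U$. The gluing map of that divisor is finite and surjective. So there is a smooth proper $Z'$, generically finite over $Z$, whose map to $\Mgn$ factors through the gluing map. Then $\Lambda$ vanishes on $Z'$, and hence on $Z$.

By Deligne's theorem and the projection formula, $\Lambda$ annihilates every class of $Y$ that vanishes on $U$. This proves the second assertion. Applied to $y-\mu^*\mu_*y$, it also proves surjectivity. Injectivity follows from the injectivity of $\mu^*$ on cohomology.
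\end{proof}

\begin{lemma}\label{lem:cone}
Every $\ell\in\Amp(U)$ polarizes $\sfK(\Lambda)$.
\end{lemma}

\begin{proof}
Write $\ell=\sum c_i\ell_i$, where $c_i>0$ and the $\mathbb Q$-divisors $\ell_i$ are ample on $U$. Fix a line bundle $H$ pulled back from an ample bundle on the coarse space of $\Mgn$. For $N$ large and divisible, each $N\ell_i-H$ is generated on $U$ by finitely many sections. After a twist by a divisor supported on $\Mgn\setminus U$, these sections extend to $\Mgn$. Their base loci are disjoint from $U$.

Principalize all the base ideals by blow-ups with smooth centers over $\Mgn\setminus U$. On the resulting stack $Y$ we obtain globally generated line bundles $F_i$ with $F_i|_U=(N\ell_i-H)|_U$. There is an exceptional $\mathbb Q$-divisor $E$ for which $H-E$ is ample on $Y$. The class $N^{-1}\sum c_i(F_i+H-E)$ is then ample on $Y$ and agrees with $\ell$ on $U$. Now apply Lemmas~\ref{lem:Hodge} and~\ref{lem:model}.
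\end{proof}

\subsection{Theta divisors and the proof of the main theorem}
Let $\mathcal X_g\to\mathcal A_g$ be the universal principally polarized abelian variety. Let $\Theta$ be the symmetric theta class, a $\mathbb Q$-divisor class trivialized along the zero section. The next lemma is Tate's familiar rescaling argument.

\begin{lemma}\label{lem:theta}
The class $\Theta+\varepsilon\lambda_1$ is ample on $\mathcal X_g$ for every rational $\varepsilon>0$.
\end{lemma}

\begin{proof}
The class $\Theta$ is relatively ample and $\lambda_1$ is ample on $\mathcal A_g$, so $\Theta+c\lambda_1$ is ample for some $c$. Multiplication by $N$ is finite and pulls this class back to $N^2\Theta+c\lambda_1$. Hence $\Theta+cN^{-2}\lambda_1$ is ample. Take $N$ large and add a positive multiple of the semiample class $\lambda_1$.
\end{proof}

For a morphism $s\colon\cM^{\ct}_{g,n}\to\mathcal X_g$ over the Torelli map, let $\theta_s$ be any extension of $s^*\Theta$ to a $\mathbb Q$-divisor class on $\Mgn$.

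\begin{lemma}\label{lem:nef}
If $\nu=\theta_s$ or $\nu=\psi_i$, then $\Amp(U)+t\nu\subset\Amp(U)$ for all $t\ge0$.
\end{lemma}

\begin{proof}
First, $\nu+\varepsilon\kappa_1$ is ample on $U$ for every rational $\varepsilon>0$. For $\psi_i$ this holds because $\psi_i$ is nef. For $\theta_s$ write
\[
\theta_s+\varepsilon\kappa_1=(\theta_s+\varepsilon'\lambda_1)+(\varepsilon\kappa_1-\varepsilon'\lambda_1).
\]
The first summand is semiample on $U$ by Lemma~\ref{lem:theta}, and the second is ample for small $\varepsilon'>0$.

Now let $\ell\in\Amp(U)$. Then $\ell-\eta\kappa_1\in\Amp(U)$ for some $\eta>0$. Choosing $\varepsilon$ with $t\varepsilon<\eta$, we get
\[
\ell+t\nu=(\ell-\eta\kappa_1)+t(\nu+\varepsilon\kappa_1)+(\eta-t\varepsilon)\kappa_1\in\Amp(U).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The divisor $\sum a_ix_i$ defines an Abel--Jacobi map $s_a\colon\cM^{\ct}_{g,n}\to\mathcal X_g$. On compact type, $\DR_g(a)=(s_a^*\Theta)^g/g!$ by~\cite{Hain,MW}. Hence $\Lambda\,\DR_g(a)=\Lambda\,\theta_{s_a}^g/g!$ by Lemma~\ref{lem:model}. So $\gamma$ is a positive multiple of the product of $\Lambda$ with classes covered by Lemma~\ref{lem:nef}. The theorem follows from Lemma~\ref{lem:cone} and Corollary~\ref{cor:descent} with $\mathcal C=\Amp(U)$.
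\end{proof}

\subsection{Polarizations without $\lambda_1$}
For $g\ge2$ let $\theta$ be the class $\theta_s$ on $\oM_{g,1}$ attached to the divisor $(2g-2)x-K_C$. By~\cite{Hain},
\begin{equation}\label{eq:Hain}
2\theta=4g(g-1)\psi-12\lambda_1-\sum_{h=1}^{g-1}4h(h-1)\,\delta_h\qquad\text{on }\cM_{g,1}^{\ct},
\end{equation}
where $\delta_h$ is the divisor of curves whose unmarked component has genus $h$.

\begin{proof}[Proof of Proposition~\ref{prop:psi}]
The dimension of $\lambda_h\lambda_{h-1}$ on $\oM_{h,1}$ is $h-1$. For $h=1$ we only need $\int_{\oM_{1,1}}\lambda_1>0$. For $h\ge2$ the map $s\colon\cM_{h,1}\to\mathcal X_h$ is quasi-finite, by the Torelli theorem and the finiteness of $x\mapsto(2h-2)x-K_C$. So it is quasi-affine on coarse spaces, and it pulls ample classes back to ample classes. By~\eqref{eq:Hain} we have $s^*(\Theta+6\lambda_1)=2h(h-1)\psi$ on $\cM_{h,1}$. Thus $\psi\in\Amp(\cM_{h,1})$, and Theorem~\ref{thm:main} applies. The last assertion is (HL), since $2m=(h-1)+i$.
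\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
For $g\ge2$ pull $\theta$ back to $\Mgn$ using the first point, and put $\ell:=\kappa_1+2\theta$. By Lemma~\ref{lem:nef}, $\ell\in\Amp(\cM_{g,n}^{\ct})$. The terms with $\lambda_1$ cancel by~\eqref{eq:Hain}. So on compact type $\ell$ is a combination of psi classes and separating divisors. For $g=1$ the same is true of $\ell:=\kappa_1$, since $\lambda_1$ vanishes on compact type.

Since $a_i\neq 0$, the formula of~\cite[Theorem~4]{BSSZ}, multiplied by $\lambda_g$, expresses $\psi_i\gamma$ as a linear combination of push-forwards of
\[
\DR_{g_1}(a_I,-b)\lambda_{g_1}\otimes\DR_{g_2}(a_J,b)\lambda_{g_2},\qquad b=\textstyle\sum_{j\in I}a_j,
\]
from separating divisors $\Delta$. Each such push-forward equals $\gamma[\Delta]$. Hence in $\sfK(\gamma)$ the polarization $\ell$ is a combination $\sum c_\Delta[\Delta]$.

The dimension of $\gamma$ is $g-3+n$. In case (1) we get $\ell\alpha=0$ in $\sfK(\gamma)$, and multiplication by $\ell$ is injective on $\sfK^k(\gamma)$ by (HL). In case (2), (HL) gives $\alpha\in\ell\,\sfK^{k-2}(\gamma)$.
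\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bamboo}]
For $g=1$ the dimension is zero and the statement follows from Theorem~\ref{thm:main}. Let $g\ge2$. We use the properties of $\DR_g(1,-1)\lambda_g$ listed in~\cite[Section~2.4]{BHS}. The class $\sfB^g$ annihilates all boundary divisors other than the $\Delta_h$, it restricts to $\sfB^h\otimes\sfB^{g-h}$ on $\Delta_h$, and in $\sfK(\sfB^g)$
\begin{equation}\label{eq:psi}
\psi_1=\sum_h\frac{g-h}{g}\,\Delta_h,\qquad\psi_2=\sum_h\frac hg\,\Delta_h .
\end{equation}
Thus $\psi_1+\psi_2=\delta$ and $\kappa_1=12\lambda_1$ in $\sfK(\sfB^g)$. The pull-backs of $\psi$ and $\delta_{g-h}$ from $\oM_{g,1}$ become $\psi_1$ and $\Delta_h$. Formula~\eqref{eq:Hain} now gives
\[
\kappa_1+2\theta=\sum_h\big(4(g-1)(g-h)-4(g-h)(g-h-1)\big)\Delta_h=4L_g .
\]
So $L_g$ is a polarization.

Next, restrict $L_g$ to $\Delta_h$. The self-intersection contributes $-h(g-h)$ times the sum of the psi classes at the node. By~\eqref{eq:psi}, the coefficient of $\Delta_i$, $i<h$, on the first factor is
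\[
i(g-i)-h(g-h)\frac ih=i(h-i).
\]
The second factor is symmetric. Hence $L_g$ restricts to $L_h\otimes1+1\otimes L_{g-h}$ in $\sfK(\sfB^h)\otimes\sfK(\sfB^{g-h})$. In other words, multiplication by these classes is a derivation for $\diamond$ on multiples of the bamboo classes. Since
\[
L_g\sfB^g=\sum_hh(g-h)\,\sfB^h\diamond\sfB^{g-h},
\]
the second assertion follows by induction on $j$. The third is (HL).
\end{proof}

\subsection{The pairing in degree $g-1$}
We prove Theorem~\ref{thm:pairing}. The class~\eqref{eq:detector} always vanishes on the nonseparating divisor, because of the factor $\lambda_g$. As observed in~\cite{Pixton}, the relations $\lambda_h^2=0$ on $\oM_{h,1}$ give
\[
\epsilon_h:=\iota_h^*(\lambda_g\lambda_{g-2})=\lambda_h\lambda_{h-1}\otimes\lambda_{g-h}\lambda_{g-h-1},
\]
and $\epsilon_h$ vanishes on the boundary of $\oM_{h,1}\times\oM_{g-h,1}$. Put
\[
\sfK_h:=\sfK(\epsilon_h)=\sfK(\lambda_h\lambda_{h-1})\otimes\sfK(\lambda_{g-h}\lambda_{g-h-1}),\qquad N:=\psi\otimes1+1\otimes\psi .
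\]
The dimension of $\epsilon_h$ is $g-2$. Condition (HL) says that multiplication by $\ell$ and the centered grading extend to an action of $\mathfrak{sl}_2$, so it passes to tensor products. By Proposition~\ref{prop:psi}, the map
\begin{equation}\label{eq:N}
N\colon\sfK_h^{k-2}\to\sfK_h^{k}
\end{equation}
is therefore surjective for $k\ge g-1$ and bijective for $k=g-1$.

If $2h=g$, averaging $\beta_h$ over the exchange of the two factors does not change $\iota_{h*}\beta_h$. So we take $\beta_h$ to be invariant. Let $m_h=2$ in this case and $m_h=1$ otherwise. In the excess intersection formula for $\iota_h^*\iota_{h'*}\beta_{h'}$~\cite[Section~A.4]{GP}, all terms with two edges are pushed forward from the boundary of $\oM_{h,1}\times\oM_{g-h,1}$. They are killed by $\epsilon_h$. What remains is
\[
\iota_h^*\big(\lambda_g\lambda_{g-2}\widetilde A\big)=\epsilon_h\big(\iota_h^*A-m_hN\beta_h\big).
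\]
Hence~\eqref{eq:detector} vanishes on the boundary if and only if
\begin{equation}\label{eq:solve}
m_hN\beta_h=\iota_h^*A\quad\text{in }\sfK_h\qquad\text{for all }h.
\end{equation}
These equations are solvable by~\eqref{eq:N}. For $2h=g$ both $N$ and $\iota_h^*A$ are invariant, so the average of a solution is an invariant solution. This proves (1).

Let $k=g-1$. Then~\eqref{eq:solve} determines the image of $\beta_h$ in $\sfK_h$. Since $\lambda_g\lambda_{g-2}\,\iota_{h*}\beta_h=\iota_{h*}(\epsilon_h\beta_h)$, it determines $A^\sharp$. The map $A\mapsto A^\sharp$ is linear, rational, and compatible with Hodge types.

If $A=\iota_{h*}\beta$, we can arrange $\widetilde A=0$. If $A$ is pushed forward from the nonseparating divisor, then $\lambda_gA=0$ and we can take all $\beta_h=0$. In both cases $A^\sharp=0$ by uniqueness. By Deligne's theorem $A^\sharp$ depends only on $A|_{\cM_g}$. Since $A^\sharp$ vanishes on the boundary,
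\[
Q(A,A')=\int_{\oM_g}\lambda_g\lambda_{g-2}\,\widetilde A\,\widetilde{A'} .
\]
This expression is $(-1)^{g-1}$-symmetric, which completes the proof of (2).

For (3), take $Y=\oM_g$ and $T=P\times_YP$, and let $\gamma:=\xi_1^{2g-1}\xi_2^{2g-3}$. The dimension of $\gamma$ is $g-1$. By Corollary~\ref{cor:descent}, the class $\ell=\kappa_1+\xi_1+\xi_2$ polarizes $\sfK(\gamma)$. By~\eqref{eq:Segre}, for $\alpha\in H^*(\oM_g)$,
\[
\int_T\gamma\,\xi_1^i\xi_2^j\,\alpha=\int_{\oM_g}\lambda_{g+i}\lambda_{g-2+j}\,\alpha .
\]
It follows that in $\sfK(\gamma)$:
\begin{itemize}
\item $\xi_1=0$;
\item $\xi_2\alpha=0$ if $\lambda_g\lambda_{g-1}\alpha=0$;
\item $\alpha=0$ if and only if $\lambda_g\lambda_{g-2}\alpha=\lambda_g\lambda_{g-1}\alpha=0$.
\end{itemize}
Choose $\widetilde A$ of type $(p,q)$. We have $\lambda_g\lambda_{g-1}\widetilde A=\lambda_g\lambda_{g-1}A=0$. So the hypotheses of (3) give $\ell\widetilde A=0$ and $\widetilde A\ne0$ in $\sfK(\gamma)$. The required inequality is (HR) for $\widetilde A$.\qed

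\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:concave}]
We may assume $\sum d_i=g-3+n$. Nonnegativity is Theorem~\ref{thm:main} in dimension zero. The class $\gamma=\DR_g(a)\lambda_g\psi^{d-e_i-e_j}$ has dimension two, and we may assume $\gamma\ne0$. By (HL) and (HR), the form $\int\gamma\alpha\beta$ on real $(1,1)$-classes has exactly one positive eigenvalue. Its Gram matrix on $\psi_i,\psi_j$ has nonnegative diagonal entries and is not positive definite. So its determinant is at most zero.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Faber}]
(1) Perfectness implies that $R^*(U)\to\sfK(\Lambda)$ is injective. Let $D$ be the dimension of $\Lambda$. By (HL), the map $\kappa_1^{D-2d}\colon R^d(U)\to R^{D-d}(U)$ is injective for $2d\le D$. It is bijective because the two spaces have the same dimension. Primitive classes of $R^*(U)$ are primitive in $\sfK(\Lambda)$, so (HR) gives positivity.

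(2) In $\sfK(\gamma)$ write $\alpha=\alpha_0+\kappa_1\beta$ with $\alpha_0$ primitive. The class $\beta$ is a rational Hodge class of degree $2d-2$. So $\beta$ is tautological, and then so is $\alpha_0$. Therefore
\[
0=\int\gamma\,\alpha\,\alpha_0\,\kappa_1^{D-2d}=\int\gamma\,\alpha_0^2\,\kappa_1^{D-2d},
\]
and $\alpha_0=0$ by (HR). It follows that $\int\gamma\,\beta\beta'\kappa_1^{D-2d+2}=0$ for every rational Hodge class $\beta'$ of degree $2d-2$. This form is nondegenerate on such classes, since their Lefschetz decomposition is orthogonal with definite summands. Hence $\beta=0$, and $\alpha=0$ in $\sfK(\gamma)$.
\end{proof}

\end{document}
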